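\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\kk}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\D}{\mathbf{D}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfv}{\mathsf{v}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
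\DeclareMathOperator{\dist}{dist}

\title{On Global Solutions without Symmetry to the Free-Boundary Relativistic Euler Equations with a Physical Vacuum Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a relativistic gas with equation of state $p=\rho^{1+\kk}$ and a physical vacuum boundary in Minkowski spacetime $\mathbb M^{1+d}$, for all $\kk>0$ and $d\ge1$. We prove that small densities of arbitrary shape launch future-global solutions whenever the free flow of the initial velocity expands non-degenerately. No symmetry is assumed, and the velocity need not be close to a linear or irrotational field. We also find the sharp rate at which the particles attain their final velocities. The hypothesis on the velocity is optimal among $C^1$-open conditions: any field violating it can be approximated in $C^1$ by fields for which a gas of small density breaks down in finite time. The main tool is a weighted Eulerian energy identity that requires neither a vorticity equation nor elliptic estimates.
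\end{abstract}

\tableofcontents

\section{Introduction}
This article concerns a bounded body of relativistic gas in $\mathbb M^{1+d}$, in units where the speed of light is one. The unknowns are the energy density $\rho\ge0$ and a future-directed unit timelike vector field $u$. With $m$ the Minkowski metric, they satisfy
\begin{equation}\label{RE}
\p_\mu\big((\rho+p)u^\mu u^\nu+p\,m^{\mu\nu}\big)=0,\qquad p=\rho^{1+\kk},\qquad \kk>0,
\end{equation}
in the moving domain $\Omega_t=\{x:\rho(t,x)>0\}$, whose boundary travels with the gas. We write
\[
r=\frac{1+\kk}{\kk}\rho^\kk,\qquad b^i=\frac{u^i}{u^0}.
\]
Thus $\kk r<1$ is the square of the sound speed, and $b$, with $|b|<1$, is the coordinate velocity. We impose the \emph{physical vacuum} condition $r\approx\dist(\cdot,\p\Omega_t)$.

\subsection{History and Background}
For the classical Euler equations, the local theory of the physical vacuum is due to Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}, and in Eulerian coordinates to Ifrim--Tataru \cite{IT}. For \eqref{RE}, a priori estimates were obtained in \cite{JLM,HSS}. Disconzi--Ifrim--Tataru \cite{DIT} then proved local well-posedness and a continuation criterion.

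Smooth solutions may form shocks \cite{Chr}, so a global result needs a stabilizing mechanism. Serre \cite{Serre} and Grassin \cite{Grassin} showed that expansion provides one for the classical equations on $\R^d$. They compare a gas of small density with the pressureless flow, assuming that the spectrum of the initial velocity gradient stays away from $(-\infty,0]$. Their sound speed is smooth across the vacuum, which excludes a physical vacuum boundary. With such a boundary, Sideris \cite{Sid} found global affine motions, whose stability was proved by Had\v zi\'c--Jang \cite{HJ} and Shkoller--Sideris \cite{SS}. Parmeshwar--Had\v zi\'c--Jang \cite{PHJ} treated general small densities on a ball, with initial velocity close to $x$.

The closest earlier work is that of Disconzi--Hu--Luo \cite{DHL}, which to our knowledge contains the only previous global theorem for this free-boundary problem. It treats $d=3$, $\kk\in(0,\frac23]$, and spherically symmetric data of small density whose velocity is close to $\lam_1x/\lam_0$ on a ball of radius $\lam_0$, where $\lam_1\in(0,1)$. Its authors expect an extension to $\kk\in(0,1)$. We remove the symmetry and the restrictions on $d$, $\kk$ and the domain, and we determine the admissible velocities up to a nowhere dense set.

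Let $\Omega\subset\R^d$ be a bounded open set with smooth boundary. A \emph{profile} is a function $w\in C^\infty(\overline\Omega)$ that is positive in $\Omega$, with $w=0$ and $\nabla w\ne0$ on $\p\Omega$. Let $\mathcal V$ be the set of $b_0\in C^\infty(\overline\Omega;\R^d)$ with $\max|b_0|<1$.

\begin{defn}
A field $b_0\in\mathcal V$ is \emph{expanding} if, for some $c>0$,
\[
|a-a'+t(b_0(a)-b_0(a'))|\ge c(1+t)|a-a'|\qquad\text{for all }a,a'\in\Omega,\ t\ge0.
\]
It is \emph{colliding} if there are distinct points $a_+,a_-\in\Omega$ and a time $T>0$ such that
\[
a_++Tb_0(a_+)=a_-+Tb_0(a_-),\qquad \det(\Id+t\nabla b_0(a_\pm))\neq0\quad\text{for }0\le t\le T.
\]
\end{defn}

\begin{thm}[Main Theorem: a Rough Version]\label{thm:rough}
Let $d\ge1$ and $\kk>0$. Given a profile $w$ and $b_0\in\mathcal V$, consider \eqref{RE} with initial data $r=\delta w$, $b=b_0$.
\begin{enumerate}
\item If $b_0$ is expanding, then for all sufficiently small $\delta>0$ the solution is future-global and keeps a physical vacuum boundary. As $t\to\infty$, the rescaled domain $\Omega_t/t$ and the rescaled density $t^d\rho(t,t\,\cdot)$ converge.
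\item If $b_0$ is colliding at time $T$, then for all sufficiently small $\delta>0$ there is no classical solution on $[0,T]$.
\item The expanding fields and the colliding fields form two disjoint $C^1$-open subsets of $\mathcal V$, and their union is $C^1$-dense.
\end{enumerate}
In particular, the expanding fields are exactly the $C^1$-interior of the set of fields for which the solution is global for all small $\delta$.
\end{thm}

Part 1 is made precise in Theorem \ref{thm:precise}. That theorem applies to an open set of data in the Sobolev space $\HH^N$ of \cite{DIT}, for every even $N$ above the local well-posedness threshold $d+2+\frac1\kk$.

\begin{rmk}
\begin{enumerate}
\item By compactness, $b_0$ is expanding if and only if two conditions hold on $\overline\Omega$. First, $\nabla b_0$ has no eigenvalue in $(-\infty,0]$, which is the condition of Serre and Grassin. Second, $b_0(a)-b_0(a')$ is never a non-positive multiple of $a-a'$ when $a\neq a'$. Examples are the uniformly monotone fields, such as those of \cite{DHL}, and the affine fields without eigenvalues in $(-\infty,0]$. The vorticity may be much larger than the divergence, and $\max|b_0|$ may be arbitrarily close to $1$.
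\item The proofs also apply to the classical Euler equations, with \cite{IT} in place of \cite{DIT} (see Remark \ref{rmk:newton}). They extend the global existence statement of \cite{PHJ} to general domains and general expanding velocities.
\item We prove nothing about large densities, or about the nowhere dense set of fields that are neither expanding nor colliding, such as $b_0=0$. In part 2 we do not identify the type of the singularity.
\end{enumerate}
\end{rmk}

\subsection{Main Difficulties and Methodology}
\begin{enumerate}
\item \textbf{Vorticity at the vacuum boundary.} Without symmetry, the known high-order estimates couple an acoustic energy to a transport estimate for the vorticity \cite{JM,JLM,DIT}. Here the vorticity is not small, and each such step would have to be uniform in time.
\item \textbf{No small perturbation variable.} The velocity is far from any explicit solution. The estimates must therefore be linear in the highest norm, with time-integrable coefficients.
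\item \textbf{Unequal decay rates.} In self-similar variables, the velocity perturbation is damped like $t^{-1}$ and the sound speed like $t^{-d\kk/2}$. When $d\kk>2$, the energy does not bound the top derivatives of the rescaled density uniformly in time.
\end{enumerate}

\subsubsection*{Methodology}
We stay in Eulerian coordinates and commute the equations with $N$ ordinary spatial derivatives. Put $\alpha=1/\kk$ and $\sigma=N+\alpha$, and consider the model system
\[
\p_tS+\kk R\dv W+W\cdot\nabla R=0,\qquad \p_tW+\nabla S=0
\]
on $\{R>0\}$, where $R$ is an affine function. The key observation is that this system conserves
\begin{equation}\label{model}
\int\alpha R^{\sigma-1}|\nabla^NS|^2+R^\sigma\Big(\frac\alpha\sigma|\nabla^NW|^2+\frac N\sigma|\nabla^{N-1}\dv W|^2\Big).
\end{equation}
This quantity controls all $N$-th derivatives of $W$, so the vorticity never has to be estimated separately. We show that the identity survives for \eqref{RE}, once all indices are contracted with a suitable metric. The weights, and the idea of combining a full gradient with a divergence, go back to the Lagrangian energies of \cite{JM}. We have not found the identity for \eqref{model} in the literature.

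The error terms are bounded linearly in the energy. To do this we use pointwise interpolation by maximal functions, in the manner of \cite{Hed,MS}; related weighted interpolation inequalities appear in \cite{IT,DIT}. The low norms are then controlled by comparing the particle paths with straight lines, as suggested by \cite{Serre,Grassin}. Our rescaling is that of \cite{PHJ}, and the idea of letting the top norm of the density grow when $d\kk>2$ comes from \cite{SS}.

For the breakdown result, we apply the existence theorem to two small pieces of the gas. By finite speed of propagation, a classical solution would have to agree with both pieces at the moment when they pass through each other. For the classical equations, breakdown caused by a negative eigenvalue of the velocity gradient is studied in \cite{GJ}.

\subsection{Organization of the Paper}
\begin{itemize}
\item Section \ref{sec:form} rewrites the equations in self-similar variables, and Section \ref{sec:func} states the weighted inequalities, which are proved in Appendix \ref{sec:tool}.
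\item Section \ref{sec:high} derives the high-order equations, and Section \ref{sec:energy} proves the main energy inequality.
\item Section \ref{sec:lwp} recalls the local theory. Section \ref{sec:global} proves global existence and the asymptotics.
\item Section \ref{sec:break} proves parts 2 and 3 of Theorem \ref{thm:rough}.
\end{itemize}

\subsection{List of Notations}
\begin{itemize}
\item We fix an even integer $N>d+2+\frac1\kk$ and set
\[
\alpha=\frac1\kk,\qquad\beta=d\kk,\qquad\sigma=N+\alpha,\qquad\lam=\min\Big\{1,\frac\beta2\Big\}.
\]
We also fix $\gamma\in(0,\frac18)$ with $4\gamma<N-d-2-\alpha$.
\item $\BB(a,h)$ is an open ball, and repeated Latin indices are summed from $1$ to $d$.
\item $\|f\|_{C^1}=\sup|f|+\sup|\nabla f|$. For $1<s<2$, the norm $\|f\|_{C^s}$ adds to this the $(s-1)$-H\"older seminorm of $\nabla f$, taken over all pairs of points of the domain.
\item Implicit constants depend only on $d,\kk,N,\gamma$ and on the parameter $L$ or $K$ of the statement at hand. They never depend on $\delta$ or on time.
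\end{itemize}

\section{A Self-Similar Formulation of the Relativistic Euler Equations}\label{sec:form}
\subsection{Good Variables}
Let $\langle r\rangle=1+\rho^\kk$ and $v^\mu=\langle r\rangle^{1+\alpha}u^\mu$. We write $v$ for the spatial part, so that $v^0=(\langle r\rangle^{2+2\alpha}+|v|^2)^{1/2}$ and $b=v/v^0$. By \cite[Section 1.2]{DIT}, the system \eqref{RE} is equivalent to
\begin{equation}\label{rv}
D_tr+rG^{ij}\p_iv_j+r\sfa_1v\cdot\nabla r=0,\qquad D_tv+\sfa_2\nabla r=0,\qquad D_t=\p_t+b\cdot\nabla,
\end{equation}
where
\[
G=\frac{\kk\langle r\rangle}{\sfa_0v^0}(\Id-b\otimes b),\quad \sfa_0=1-\kk r|b|^2,\quad \sfa_1=-\frac{2\kk\langle r\rangle^{2+2\alpha}}{\sfa_0(v^0)^3},\quad \sfa_2=\frac{\langle r\rangle^{1+2\alpha}}{v^0}.
\]
We replace $v$ by
\[
U=\frac{v}{\sqrt{1+|v|^2}},
\]
which agrees with $b$ where $r=0$. The matrix $M=\p U/\p v=(1+|v|^2)^{-1/2}(\Id-U\otimes U)$ is symmetric and positive definite. Set $H=\sfa_2M$, $P=GM^{-1}$ and $Q=\sfa_1v$. Then \eqref{rv} becomes
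\begin{equation}\label{rU}
D_tr+rP^i_k\p_iU^k+rQ\cdot\nabla r=0,\qquad D_tU+H\nabla r=0.
\end{equation}
At $r=0$ we have $G=\kk M$. This gives the following structure, which is all that the energy estimate uses:
\begin{equation}\label{structure}
\begin{gathered}
b=U+rB,\qquad P|_{r=0}=\kk\,\Id,\qquad \operatorname{tr}P=\beta+rq,\\
H\ \text{ and }\ g:=\alpha PH=\alpha\sfa_2G\ \text{ are symmetric and positive definite.}
\end{gathered}
\end{equation}
Here $B,H,P,Q,q,g$ are smooth functions of $(r,U)$ on $\{0\le\kk r<1,\ |U|<1\}$. We call them the \emph{coefficients}.

\begin{rmk}\label{rmk:newton}
The classical Euler equations have the form \eqref{rU}--\eqref{structure} with $B=Q=0$, $q=0$, $H=\Id$ and $P=\kk\,\Id$.
\end{rmk}

\subsection{Scaling Ansatz}
Given $\delta\in(0,1]$, set
\[
\tau=\log(1+t),\qquad y=\frac{x}{1+t},\qquad \ve=\sqrt\delta\,e^{-\beta\tau/2},\qquad \OO_\tau=\frac{\Omega_t}{1+t},
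\]
and define $R$, $S$ and $W$ by
\[
r=\ve^2R=\ve S,\qquad U=y+W.
\]
The rescaled material derivative is
\[
\D=(1+t)D_t=\p_\tau+\zeta\cdot\nabla_y,\qquad \zeta=W+\ve SB.
\]
Spatial derivatives of the rescaled unknowns are always taken in $y$. Since $\p_\tau\ve^2=-\beta\ve^2$ and $\D y=\zeta$, the system \eqref{rU} reads
\begin{align}
\D W+W+\ve H\nabla S&=-\ve SB,\label{eqW}\\
\D S+\tfrac\beta2S+S\NN&=0,\qquad \NN:=P^i_k\p_iW^k+\ve Q\cdot\nabla S+\ve qS.\label{eqS}
\end{align}
The coefficients are evaluated at $(\ve S,y+W)$. We shall also use these equations in the form
\begin{equation}\label{eqRU}
\D R=-R\NN,\qquad \D U=-\ve H\nabla S=-\ve^2H\nabla R.
\end{equation}

\section{Functional Setup}\label{sec:func}
\begin{defn}
Let $L\ge1$, and let $\OO\subset\BB(0,L)$ be open. A continuous function $R$ on $\overline\OO$ is an \emph{$L$-weight} if there is a function $\psi\in C^{1+\gamma}(\overline\OO)$, positive in $\OO$ and zero on $\p\OO$, such that
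\[
\|\psi\|_{C^{1+\gamma}}\le L,\qquad\psi+|\nabla\psi|\ge L^{-1},\qquad L^{-1}\psi\le R\le L\psi.
\]
\end{defn}
No bound on the derivatives of $R$ itself is required. In the next three lemmas, $R$ is an $L$-weight on $\OO$.

\begin{lem}[Geometry]\label{lem:cone}
There is $c=c(L)\in(0,1)$ with the following property. For each $y_0\in\OO$ there is a unit vector $e$ such that, for all $y\in\OO\cap\BB(y_0,c)$, the cones
\[
\Gamma(y,\ell)=\{y+\varrho\xi:\ 0<\varrho<\ell,\ |\xi|=1,\ |\xi-e|<c\},\qquad \ell\le c,
\]
lie in $\OO$, and
\begin{equation}\label{cone}
R(z)\ge c\,(R(y)+|z-y|)\qquad\text{for }z\in\Gamma(y,c).
\end{equation}
Moreover $R\approx\dist(\cdot,\p\OO)$, and $|f(y)-f(y')|\lesssim\|f\|_{C^1}|y-y'|$ for all $f\in C^1(\overline\OO)$.
\end{lem}

\begin{lem}[Embedding and interpolation]\label{lem:sob}
Let $\nu\in\{\sigma-1,\sigma\}$, and let $1<s<2$ satisfy $s<N-\frac{d+\nu}2$. Then, for $f\in H^N_{\rm loc}(\OO)$,
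\begin{equation}\label{sob}
\|f\|_{C^s}+\|R^{2-s}\nabla^2f\|_{L^\infty}\lesssim\|f\|_{L^\infty}+\|R^{\nu/2}\nabla^Nf\|_{L^2}.
\end{equation}
For any $1<s<s'<2$ there is $\vartheta=\vartheta(s,s')>0$ such that
\begin{equation}\label{interp}
\|f\|_{C^s}\lesssim\|f\|_{L^\infty}^{\vartheta}\|f\|_{C^{s'}}^{1-\vartheta}.
\end{equation}
\end{lem}
By our choice of $\gamma$, the bound \eqref{sob} holds for $(\nu,s)=(\sigma,1+2\gamma)$ and for $(\nu,s)=(\sigma-1,\frac32+2\gamma)$.

For a scalar $S$ and a vector field $W$ on $\OO$, and for $\ve>0$, we define the \emph{high-order norm} and the \emph{control norm}
\begin{equation}\label{EA}
E=\int_\OO R^{\sigma-1}|\nabla^NS|^2+R^\sigma|\nabla^NW|^2\,dy,\qquad A=\ve+\|S\|_{C^{3/2}}+\|W\|_{C^1}.
\end{equation}

\begin{lem}[Products]\label{lem:prod}
Let $\Pi=\prod_{i=1}^k|\nabla^{n_i}Z_i|$, where
\begin{equation}\label{range}
Z_i\in\{S,W\},\qquad1\le n_i\le N,\qquad n_1+\dots+n_k\le N+1,
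\end{equation}
and $k\ge1$. Then the following bounds hold.
\begin{enumerate}
\item[(i)] $\|R^{\sigma/2}\Pi\|_{L^2}\lesssim A^{k-1}(A+\sqrt E)$.
\item[(ii)] If some $Z_i$ equals $S$, and $\Pi$ is not the product $|\nabla S||\nabla^NW|$, then $\|R^{(\sigma-1)/2}\Pi\|_{L^2}\lesssim A^{k-1}(A+\sqrt E)$.
\end{enumerate}
\end{lem}

\section{The Differentiated High-Order Equations}\label{sec:high}
In this section and the next, $(S,W)$ is a solution of \eqref{eqW}--\eqref{eqS} that is $C^{N+2}$ up to the boundary. We assume that, at the times considered,
\begin{equation}\label{HL}
R\text{ is an $L$-weight on }\OO_\tau,\qquad\kk r\le\tfrac12,\qquad|U|\le1-L^{-1},\qquad A\le L.
\end{equation}
Then $(r,U)$ stays in a compact subset of the domain of the coefficients. Moreover, by \eqref{eqRU}, every coefficient $F$, as well as $F=H^{-1}$, satisfies
\begin{equation}\label{coef}
|F|+|\nabla F|\lesssim1,\qquad|\D F|\lesssim\ve.
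\end{equation}
We also have $|\NN|+|\nabla\zeta|\lesssim A$.

\begin{defn}
An \emph{error of Type I} is a finite sum of terms, each bounded in absolute value by
\[
C\,\ve^mS^l\prod_{i=1}^k|\nabla^{n_i}Z_i|,\qquad k,l,m\ge0,\qquad k+l+m\ge2,
\]
where \eqref{range} holds. It is of \emph{Type II} if, in each term, either $l\ge1$ or the product satisfies the hypothesis of Lemma \ref{lem:prod}(ii). We denote such errors by $\mathfrak R_{\rm I}$ and $\mathfrak R_{\rm II}$.
\end{defn}

\begin{lem}\label{lem:err}
We have $\|R^{\sigma/2}\mathfrak R_{\rm I}\|_{L^2}+\|R^{(\sigma-1)/2}\mathfrak R_{\rm II}\|_{L^2}\lesssim A(A+\sqrt E)$.
\end{lem}
\begin{proof}
Recall that $\ve+S\le A\lesssim1$. A Type I term with $k=0$ is $O(A^2)$. For $k\geq1$, Lemma \ref{lem:prod}(i) gives the bound $A^{k+l+m-1}(A+\sqrt E)$. A Type II term with $l\ge1$ reduces to Type I, because $R^{(\sigma-1)/2}S\lesssim\ve R^{\sigma/2}$. The remaining Type II terms are covered by Lemma \ref{lem:prod}(ii).
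\end{proof}

Let $I=(i_1,\dots,i_N)$ and $J$ denote ordered lists of $N$ and $N-1$ indices, respectively. Write $\p_I=\p_{i_1}\cdots\p_{i_N}$, and let $I\setminus n$ be the list $I$ with its $n$-th entry removed. The top-order unknowns are
\[
\sfs_I=\p_IS,\qquad\sfv_{j,I}=(H^{-1})_{jk}\p_IW^k,\qquad\sfd_J=g^{ij}\sfv_{j,iJ}.
\]

\begin{prop}\label{prop:high}
Under \eqref{HL},
\begin{align}
(\D+1)\sfv_{j,I}+\ve\p_j\sfs_I&=\mathfrak R_{\rm I},\label{hv}\\
(\D+1)\sfd_J+\ve g^{ij}\p_i\sfs_{jJ}&=\mathfrak R_{\rm I},\label{hd}\\
\alpha\big(\D+\tfrac\beta2+\ve SQ\cdot\nabla\big)\sfs_I+\ve\Big(Rg^{ij}\p_i\sfv_{j,I}+\alpha g^{ij}\p_iR\,\sfv_{j,I}+\sum_{n=1}^N\p_{i_n}R\,\sfd_{I\setminus n}\Big)&=\mathfrak R_{\rm II}.\label{hs}
\end{align}
\end{prop}
\begin{proof}
By the chain rule, a derivative of order $n$ of a coefficient is a sum of bounded functions times products of derivatives of $\ve S$ and $W$. These products may be empty, and their total order is at most $n$.

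Applying $\p_I$ to \eqref{eqW} gives
\[
(\D+1)\p_IW+\ve H\nabla\sfs_I=-[\p_I,\zeta\cdot\nabla]W-\ve[\p_I,H]\nabla S-\ve\p_I(SB).
\]
Every term on the right is at least quadratic in $(\ve,S,W)$. It contains at most $N+1$ derivatives in total, and at most $N$ on any one factor. Hence the right side is of Type I. Multiplying by $H^{-1}$ and using \eqref{coef} yields \eqref{hv}. Contracting \eqref{hv} with $g$ and using \eqref{coef} again yields \eqref{hd}.

Next apply $\p_I$ to \eqref{eqS}. Apart from $(\D+\frac\beta2)\sfs_I$, we obtain
\[
[\p_I,\zeta\cdot\nabla]S+\p_I(SP^i_k\p_iW^k)+\ve\p_I(SQ\cdot\nabla S+qS^2).
\]
Every term here is at least quadratic and has $S$, or a derivative of $S$, as a factor. So it is of Type II unless it is of one of two kinds.
\begin{itemize}
\item It has $N+1$ derivatives on a single factor. These terms are $SP^i_k\p_i\p_IW^k$ and $\ve SQ\cdot\nabla\sfs_I$.
\item It has the form $\nabla S\,\nabla^NW$, with no undifferentiated factor $S$. These terms are $\p_IW^k\p_kS$, from the commutator, and $\sum_n\p_{i_n}S\,P^i_k\p_i\p_{I\setminus n}W^k$. Indeed, if $\nabla^NW$ is produced by differentiating a coefficient, then all $N$ derivatives have fallen on that coefficient, and an undifferentiated $S$ remains.
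\end{itemize}
Multiply the equation by $\alpha$, and note that $\alpha P^i_k\p_IW^k=g^{ij}\sfv_{j,I}$. Using $S=\ve R$, the bounds \eqref{coef}, and $\alpha P=\Id+O(\ve S)$, we find
\begin{align*}
\alpha SP^i_k\p_i\p_IW^k&=\ve Rg^{ij}\p_i\sfv_{j,I}+O(S|\nabla^NW|),\\
\alpha\,\p_IW^k\p_kS&=\ve\alpha g^{ij}\p_iR\,\sfv_{j,I}+O(\ve S|\nabla S||\nabla^NW|),\\
\alpha\,\p_{i_n}S\,P^i_k\p_i\p_{I\setminus n}W^k&=\ve\,\p_{i_n}R\,\sfd_{I\setminus n}.
\end{align*}
Both remainders are of Type II, which proves \eqref{hs}.
\end{proof}

\section{Energy Estimates: Main Energy Inequality}\label{sec:energy}
Let $\langle\cdot,\cdot\rangle$ and $|\cdot|_g$ be the inner product and norm obtained by contracting all free indices with $g^{ij}$. We regard $\sfs=(\sfs_I)$ and $\sfv_j=(\sfv_{j,I})$ as tensors with $N$ free indices. We regard $\sfs_j=(\sfs_{jJ})$ and $\sfd=(\sfd_J)$ as tensors with $N-1$ free indices.

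\begin{defn}
With $|\sfv|_g^2=g^{ij}\langle\sfv_i,\sfv_j\rangle$, the \emph{$N$-th order energy} is
\[
\EE=\int_{\OO_\tau}\alpha R^{\sigma-1}|\sfs|_g^2+R^\sigma\Big(\frac\alpha\sigma|\sfv|_g^2+\frac N\sigma|\sfd|_g^2\Big)\,dy.
\]
\end{defn}
Since $g$ and $H$ are uniformly positive definite under \eqref{HL}, we have $\EE\approx E$.

\begin{prop}[Main Energy Inequality]\label{prop:energy}
Under \eqref{HL},
\begin{equation}\label{energy}
\frac{d\EE}{d\tau}+2\lam\EE\le C(L)\,A\,(A^2+\EE).
\end{equation}
\end{prop}
\begin{proof}
The domain $\OO_\tau$ is transported by $\zeta$. Also $|\dv\zeta|+|\D g|\lesssim A$ and $|\D R|\lesssim AR$. Therefore
\[
\frac12\frac{d\EE}{d\tau}=\int\alpha R^{\sigma-1}\langle\sfs,\D\sfs\rangle+\frac{R^\sigma}\sigma\Big(\alpha g^{ij}\langle\sfv_i,\D\sfv_j\rangle+N\langle\sfd,\D\sfd\rangle\Big)+O(AE).
\]
We insert \eqref{hv}--\eqref{hs}. The damping terms contribute at most $-\lam\EE$. By Lemma \ref{lem:err}, the errors contribute $O(A(A+\sqrt E)\sqrt E)$. The term containing $Q$ is $O(AE)$ after one integration by parts, since
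\[
|\dv(R^{\sigma-1}SQ)|=\ve|\dv(R^\sigma Q)|\lesssim AR^{\sigma-1}.
\]
Because $\sfs$ is a symmetric tensor, the $N$ terms of the sum in \eqref{hs} contribute equally. What remains is $-\ve\int\mathcal I$, where
\begin{align*}
\mathcal I={}&R^\sigma\langle\sfs,g^{ij}\p_i\sfv_j\rangle+R^{\sigma-1}\p_iR\,g^{ij}\big(\alpha\langle\sfs,\sfv_j\rangle+N\langle\sfs_j,\sfd\rangle\big)\\
&+\frac{R^\sigma}\sigma g^{ij}\big(\alpha\langle\p_i\sfs,\sfv_j\rangle+N\langle\p_i\sfs_j,\sfd\rangle\big).
\end{align*}

We claim that $\mathcal I$ is a divergence, up to an acceptable error. Consider the flux
\[
\mathcal J^i=\frac{R^\sigma}\sigma g^{ij}\big(\alpha\langle\sfs,\sfv_j\rangle+N\langle\sfs_j,\sfd\rangle\big).
\]
In $\p_i\mathcal J^i$, differentiating $R^\sigma$ gives the second term of $\mathcal I$, and differentiating $\sfs$ gives the third. Differentiating $g$ gives $O(R^\sigma|\sfs||\sfv|)$. The terms left over are
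\begin{equation}\label{left}
\frac{R^\sigma}\sigma\Big(\alpha\langle\sfs,g^{ij}\p_i\sfv_j\rangle+Ng^{km}\langle\sfs_m,\p_k\sfd\rangle\Big).
\end{equation}
Partial derivatives of $W$ commute, so \eqref{coef} gives
\[
\p_k\sfd_J=g^{ij}(H^{-1})_{jn}\p_i\p_k\p_JW^n+O(|\sfv|)=g^{ij}\p_i\sfv_{j,kJ}+O(|\sfv|).
\]
Hence $g^{km}\langle\sfs_m,\p_k\sfd\rangle=\langle\sfs,g^{ij}\p_i\sfv_j\rangle+O(|\sfs||\sfv|)$. Since $\alpha+N=\sigma$, the expression \eqref{left} equals the first term of $\mathcal I$, up to $O(R^\sigma|\sfs||\sfv|)$. We conclude that
\[
\mathcal I=\p_i\mathcal J^i+O(R^\sigma|\sfs||\sfv|).
\]
The flux vanishes on $\p\OO_\tau$, so $\ve|\int\mathcal I|\lesssim\ve E\le AE$. Collecting these bounds and using $E\approx\EE$ proves \eqref{energy}.
\end{proof}

\section{Local Existence and Uniqueness}\label{sec:lwp}
The phase space $\HH^N$ consists of the pairs $(r,v)$ such that $r$ is a non-degenerate defining function of a bounded domain $\Omega$, $\kk r<1$, and
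\begin{equation}\label{HN}
\sum_{j\le N}\int_\Omega r^{\sigma-1}|\nabla^jr|^2+r^\sigma|\nabla^jv|^2\,dx<\infty.
\end{equation}
It carries the topology defined in \cite[Section 2]{DIT} and recalled in \cite[Appendix B]{DHL}. We use two properties of this topology. First, smooth states are dense. Second, convergence implies convergence of the integrals in \eqref{HN}; by the Sobolev embedding, it also implies convergence in $C^{3/2+\gamma}\times C^{1+\gamma}$ of suitable extensions to a neighborhood of the limiting domain.

\begin{thm}[{\cite[Theorems 1.1, 1.2 and 1.4]{DIT}}]\label{thm:lwp}
Let $N>d+2+\frac1\kk$ be even.
\begin{enumerate}
\item[(a)] Each initial state in $\HH^N$ launches a unique maximal solution $(r,v)\in C([0,T_*);\HH^N)$ of \eqref{rv}. On compact subintervals of $[0,T_*)$, it depends continuously on the data.
\item[(b)] Suppose that, uniformly on $[0,T_1)$ with $T_1\le T_*$ finite, $\|r\|_{C^{3/2}}+\|v\|_{C^1}$ is bounded, $r+|\nabla r|$ is bounded below, $\kk r\le\frac12$, and the flow map is bi-Lipschitz. Then $T_1<T_*$.
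\end{enumerate}
\end{thm}
Part (b) is weaker than the criterion of \cite{DIT}. Its hypotheses bound both control norms of that paper and exclude self-contact of the boundary.

\section{The Global Existence Theorem}\label{sec:global}
\begin{defn}
Let $K\ge1$ and $T\in(0,\infty]$. A state $(\delta w,v_0)\in\HH^N$, with domain $\Omega\subset\BB(0,K)$ and coordinate velocity $b_0$, is \emph{$(K,T)$-admissible} if
\begin{gather}
\|w\|_{C^{3/2}}\le K,\qquad w+|\nabla w|\ge K^{-1},\qquad|v_0|\le K,\label{A1}\\
\int_\Omega\delta w^{\sigma-1}|\nabla^Nw|^2+w^\sigma|\nabla^Nv_0|^2\,dx\le K^2,\label{A2}\\
|a-a'+t(b_0(a)-b_0(a'))|\ge K^{-1}(1+t)|a-a'|\qquad\text{for }a,a'\in\Omega,\ 0\le t<T.\label{A3}
\end{gather}
\end{defn}

Let $X(t,a)$ be the flow of $b$, with $X(0,a)=a$.

\begin{thm}[Main Theorem: The Precise Version]\label{thm:precise}
For every $K\ge1$ there are $\delta_0,C,\vartheta>0$, depending only on $K,d,\kk,N$, with the following property. If $0<\delta\le\delta_0$ and $(\delta w,v_0)$ is $(K,T)$-admissible, then the solution exists in $\HH^N$ on $[0,T)$. For $t<T$ it satisfies
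\begin{gather}
E\le C(1+t)^{-2\lam},\qquad C^{-1}\delta w(a)\le(1+t)^{d\kk}\,r(t,X(t,a))\le C\delta w(a),\label{main1}\\
\frac{\|X(t,a)-a-tb_0(a)\|_{C^1(\overline\Omega)}}{1+t}+\|\p_tX(t,\cdot)-b_0\|_{C^1(\overline\Omega)}\le C\delta^\vartheta.\label{main2}
\end{gather}
If $T=\infty$, there are a $C^1$ embedding $b_\infty:\overline\Omega\to\BB(0,1)$ and a $C^1$ function $R_\infty$ on its image, comparable to the distance to the boundary, such that
\begin{equation}\label{main3}
\frac{X(t,\cdot)}{1+t}\to b_\infty,\qquad\frac{(1+t)^{d\kk}}\delta\,r(t,X(t,\cdot))\to R_\infty\circ b_\infty\qquad\text{in }C^1(\overline\Omega).
\end{equation}
Furthermore, there is a continuous field $\Theta$ on $\overline\Omega$, vanishing nowhere on $\p\Omega$, such that uniformly in $a$,
\begin{equation}\label{main4}
\p_tX(t,a)=b_\infty(a)+\delta(1+t)^{-d\kk}\big(\Theta(a)+O((1+t)^{-\lam})\big).
\end{equation}
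\end{thm}

The data in part 1 of Theorem \ref{thm:rough} are $(K,\infty)$-admissible, with $K$ independent of small $\delta$. So that statement follows from Theorem \ref{thm:precise}.

\begin{rmk}\label{rmk:open}
Every $(K,T)$-admissible state has a neighborhood in $\HH^N$ consisting of $(2K,T)$-admissible states, with the same $\delta$. For \eqref{A1} and \eqref{A2}, this follows from the convergence properties recalled in Section \ref{sec:lwp}. Condition \eqref{A3} is a lower Lipschitz bound for the maps $(1-\theta)a+\theta b_0(a)$, where $\theta=t/(1+t)$ ranges in a subinterval of $[0,1]$. By compactness it persists, with a slightly worse constant, for a $C^1$ extension of $b_0$ to a small neighborhood of $\overline\Omega$. It is then stable under $C^1$ perturbations. In particular, the theorem gives an open set of data in $\HH^N$ with global solutions.
\end{rmk}

\begin{rmk}
By \eqref{main4}, the difference $X(t,a)-tb_\infty(a)$ converges for every $a$ if $d\kk>1$. If $d\kk\le1$, it diverges for every $a\in\p\Omega$. Thus all particles are asymptotically free exactly when $d\kk>1$.
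\end{rmk}

\subsection{Proof of \eqref{main1} and \eqref{main2}}
Let $U_0$ and $W_0=U_0-a$ be the initial values of $U$ and $W$. By \eqref{A1}, $w$ is an $L$-weight with $L\lesssim1$. Lemma \ref{lem:sob} gives $\|v_0\|_{C^{1+2\gamma}}\lesssim1$. The chain rule and Lemma \ref{lem:prod}(i), applied to the pair $(0,v_0)$, then give $\|w^{\sigma/2}\nabla^NU_0\|_{L^2}\lesssim1$. Together with \eqref{structure}, this shows that
\begin{equation}\label{data}
E(0)+\|U_0\|_{C^{1+2\gamma}}\lesssim1,\qquad 1-|U_0|\gtrsim1,\qquad\|U_0-b_0\|_{C^1}\lesssim\delta.
\end{equation}

The map $Y(\tau,a)=X(t,a)/(1+t)$ is the flow of $\zeta$. We compare it with the free flow by setting
\[
\overline Y=\frac{a+tU_0}{1+t}=a+(1-e^{-\tau})W_0,\qquad\Xi=W\circ Y-e^{-\tau}W_0.
\]
Both $\Xi$ and $Y-\overline Y$ vanish at $\tau=0$. By \eqref{eqW} and the definitions,
\begin{gather}
\p_\tau\Xi+\Xi=-\ve(H\nabla S+SB)\circ Y,\qquad\p_\tau(Y-\overline Y)=\Xi+\ve(SB)\circ Y,\label{ode}\\
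U\circ Y-U_0=(Y-\overline Y)+\Xi.\label{UU}
\end{gather}
Our bootstrap quantity is
\[
\mathcal B(\tau)=\|Y-\overline Y\|_{C^{1+\gamma}(\overline\Omega)}+e^{\lam\tau}\Big(\|\Xi\|_{C^{1+\gamma}(\overline\Omega)}+\|S\|_{C^{3/2}(\overline{\OO_\tau})}\Big).
\]
Note that $\mathcal B(0)\le K\sqrt\delta$.

\begin{prop}[Improvement of the bootstrap assumption]\label{prop:boot}
There is $\eta=\eta(K)\in(0,1)$ such that the following holds for all sufficiently small $\delta$. Suppose that the solution is $C^{N+2}$ up to the boundary and that $\mathcal B\le\eta$ on $[0,\tau_*]$, where $e^{\tau_*}-1<T$. Then, on $[0,\tau_*]$, the map $Y$ is uniformly bi-Lipschitz, \eqref{HL} holds with $L=L(K)$, and
\begin{equation}\label{improved}
R\circ Y\approx w,\qquad A+\sqrt E\lesssim e^{-\lam\tau},\qquad\mathcal B\lesssim\delta^\vartheta.
\end{equation}
\end{prop}
\begin{proof}
\textbf{Step 1} (Geometry). By \eqref{A3}, \eqref{data} and the Lipschitz bound of Lemma \ref{lem:cone},
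\[
|Y(\tau,a)-Y(\tau,a')|\ge(K^{-1}-C\eta-C\delta)|a-a'|\ge(2K)^{-1}|a-a'|
\]
when $\eta$ and $\delta$ are small. Since $\|Y\|_{C^{1+\gamma}}\lesssim1$, it follows that $\|Y^{-1}\|_{C^{1+\gamma}}\lesssim1$. By \eqref{UU} and \eqref{data}, we also have $1-|U|\gtrsim1$ when $\eta$ is small. This fixes $\eta$. For small $\delta$ we have $\kk r=\kk\ve S\le\frac12$.

Now $W=(\Xi+e^{-\tau}W_0)\circ Y^{-1}$ and $\ve\le e^{-\lam\tau}$. Hence
\[
A\lesssim e^{-\lam\tau},\qquad|\NN|\lesssim e^{-\lam\tau}.
\]
Integrating $\D R=-R\NN$ along the flow gives $R\circ Y\approx w$. So $R$ is an $L$-weight, with $\psi=w\circ Y^{-1}$, and \eqref{HL} holds with $L=L(K)$.

\medskip
\textbf{Step 2} (High norms). By Proposition \ref{prop:energy}, the function $f=e^{2\lam\tau}\EE$ satisfies $f'\lesssim e^{-\lam\tau}(1+f)$. Since $f(0)\lesssim1$, Gr\"onwall's inequality gives $E\lesssim e^{-2\lam\tau}$. By \eqref{sob},
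\begin{equation}\label{holder}
\|S\|_{C^{3/2+2\gamma}}+\|W\|_{C^{1+2\gamma}}+\|R\nabla^2S\|_{L^\infty}+\|R\nabla^2W\|_{L^\infty}\lesssim e^{-\lam\tau}.
\end{equation}
In particular $\|\zeta\|_{C^{1+2\gamma}}\lesssim e^{-\lam\tau}$. Applying Gr\"onwall's inequality to $\p_\tau\nabla Y=(\nabla\zeta\circ Y)\nabla Y$ gives $\|Y\|_{C^{1+2\gamma}}\lesssim1$. Consequently
\begin{equation}\label{upper}
\|Y-\overline Y\|_{C^{1+2\gamma}}+e^{\lam\tau}\big(\|\Xi\|_{C^{1+2\gamma}}+\|S\|_{C^{3/2+2\gamma}}\big)\lesssim1.
\end{equation}

\textbf{Step 3} (Smallness). We have $S=\ve R\lesssim\sqrt\delta\,e^{-\lam\tau}$. Since $\lam\le1$, the first equation in \eqref{ode} gives
\[
\|\Xi\|_{L^\infty}\lesssim\int_0^\tau e^{-\lam(\tau-\tau')}\sqrt\delta\,e^{-\beta\tau'/2}e^{-\lam\tau'}\,d\tau'\lesssim\sqrt\delta\,e^{-\lam\tau}.
\]
The second equation in \eqref{ode} then gives $\|Y-\overline Y\|_{L^\infty}\lesssim\sqrt\delta$. We interpolate these three bounds with \eqref{upper} by means of \eqref{interp}. This yields $\mathcal B\lesssim\delta^\vartheta$ for some $\vartheta\in(0,\frac12]$.
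\end{proof}

Suppose first that the data are smooth. Apply Theorem \ref{thm:lwp} with an index $N'$ so large that the solution is $C^{N+2}$ up to the boundary. Then $\mathcal B$ is continuous. If $\delta_0$ is small, Proposition \ref{prop:boot} improves $\mathcal B\le\eta$ to $\mathcal B\le\eta/2$. Hence \eqref{improved} holds for all $t<\min\{T,T_*\}$.

These bounds imply the hypotheses of Theorem \ref{thm:lwp}(b) on bounded time intervals. Only the non-degeneracy of $r$ needs an argument. By \eqref{cone} and Taylor's formula, for $y\in\OO_\tau$ and $0<\varrho<c$,
\[
c\varrho\le R(y+\varrho e)\le R(y)+\varrho|\nabla R(y)|+\varrho^{3/2}\|R\|_{C^{3/2}}.
\]
The norm $\|R\|_{C^{3/2}}=\ve^{-1}\|S\|_{C^{3/2}}$ is bounded on bounded time intervals. Choosing $\varrho$ small therefore bounds $R+|\nabla R|$ from below. We conclude that $T_*\ge T$.

For general data in $\HH^N$, take smooth data converging to them. By Remark \ref{rmk:open}, these are eventually $(2K,T)$-admissible. After decreasing $\delta_0$, the corresponding solutions exist on $[0,T)$ and obey \eqref{improved} and \eqref{holder} uniformly. By Theorem \ref{thm:lwp}(a), they converge to the given solution on compact subintervals of $[0,\min\{T,T_*\})$, and so do their flows. The bounds pass to the limit by lower semicontinuity, and Theorem \ref{thm:lwp}(b) again gives $T_*\ge T$.

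Finally, \eqref{main1} is contained in \eqref{improved}. The bound \eqref{main2} follows from $\mathcal B\lesssim\delta^\vartheta$, \eqref{data}, \eqref{UU} and $b=U+\ve SB$. \qed

\subsection{Proof of \eqref{main3} and \eqref{main4}}
Let $T=\infty$. Since $\|\p_\tau Y\|_{C^1}\lesssim e^{-\lam\tau}$, the maps $Y$ converge in $C^1$ to a bi-Lipschitz map $b_\infty$. We have $U\circ Y-Y=W\circ Y=O(e^{-\lam\tau})$, so $U\circ Y$ also converges to $b_\infty$. In particular $\max|b_\infty|<1$.

Differentiating the first equation in \eqref{eqRU} gives
\[
\D\p_iR=-\p_i\zeta^j\p_jR-\NN\p_iR-R\p_i\NN.
\]
By \eqref{holder}, $R|\nabla\NN|\lesssim e^{-\lam\tau}$. Hence $|\D\nabla R|\lesssim e^{-\lam\tau}(1+|\nabla R|)$. It follows that $R\circ Y$ and $(\nabla R)\circ Y$ are bounded and converge uniformly, at the rate $e^{-\lam\tau}$. This proves \eqref{main3}. Since $R_\infty\circ b_\infty\approx w$, the function $R_\infty$ is comparable to the distance to the boundary. In particular $\nabla R_\infty\ne0$ there.

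We now integrate the second equation in \eqref{eqRU} from $\tau$ to $\infty$ and use $b=U+\ve^2RB$. This gives
\[
\p_tX=b_\infty+\int_\tau^\infty\ve^2(H\nabla R)\circ Y\,d\tau'+\ve^2(RB)\circ Y.
\]
Since $\ve^2=\delta e^{-\beta\tau}$, we obtain \eqref{main4} with
\[
\Theta=\big(\beta^{-1}H(0,\cdot)\nabla R_\infty+R_\infty B(0,\cdot)\big)\circ b_\infty.
\]
On the boundary $R_\infty=0$ and $\nabla R_\infty\ne0$, and $H$ is invertible. Hence $\Theta\ne0$ on $\p\Omega$. \qed

\section{Breakdown and Optimality of the Expansion Condition}\label{sec:break}
By a \emph{classical solution} on $[0,T]$ we mean a continuous function $r$ on $[0,T]\times\R^d$ with $0\le\kk r<1$, together with a field $v$ on $\{r>0\}$, such that $(r,v)$ is $C^1$ and solves \eqref{rv} on $\{r>0\}$. No condition other than the continuity of $r$ is imposed at the vacuum boundary. The solutions of Theorem \ref{thm:lwp} are classical in this sense.

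\subsection{Proof of Part 2 of Theorem \ref{thm:rough}}
Let $a_\pm$ and $T$ be as in the definition of a colliding field, and set $x_*=a_\pm+Tb_0(a_\pm)$.

\medskip
\textbf{Step 1} (Two model solutions). Choose $T'>T$ such that $\Id+t\nabla b_0(a_\pm)$ is invertible for $0\le t\le T'$. If $h>0$ is small, the closure of $\BB(a_\pm,2h)$ lies in $\Omega$, and \eqref{A3} holds on this ball for $t<T'$ and some $K$. Choose a profile $w_\pm$ on $\BB(a_\pm,2h)$ that equals $w$ on $\BB(a_\pm,h)$.

After enlarging $K$, the data $r=\delta w_\pm$, $b=b_0$ are $(K,T')$-admissible for all small $\delta$. Theorem \ref{thm:precise} provides solutions $(r_\pm,v_\pm)$ on $[0,T]$, with coordinate velocities $b_\pm$ and flows $X_\pm$. They satisfy \eqref{main2} and $r_\pm\lesssim\delta$.

\medskip
\textbf{Step 2} (Domain of dependence). Define
\[
\Lambda_\pm=\{(t,x):0\le t\le T,\ \phi_\pm(t,x)\le h\},\qquad\phi_\pm(t,X_\pm(t,a))=|a-a_\pm|+\frac{ht}{2T}.
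\]
These sets are compact, and $r_\pm>0$ on $\Lambda_\pm$. We claim that, for small $\delta$, any classical solution $(r,v)$ with the given data equals $(r_\pm,v_\pm)$ on $\Lambda_\pm$.

Multiplying the second equation in \eqref{rv} by $r\sfa_2^{-1}G$ produces the symmetric hyperbolic system
\[
\big(\mathcal A\,D_t+\mathcal C^i\p_i\big)\begin{pmatrix}r\\v\end{pmatrix}=0,\qquad
\mathcal A=\begin{pmatrix}1&0\\0&r\sfa_2^{-1}G\end{pmatrix},\qquad
\mathcal C^i=\begin{pmatrix}r\sfa_1v^i&rG^{i\,\cdot}\\rG^{\cdot\,i}&0\end{pmatrix}.
\]
Evaluate the coefficients, including those of $D_t$, on the model solution. Then $|\mathcal C^iz\cdot z|\lesssim\sqrt\delta\,\mathcal Az\cdot z$ for all $z\in\R^{1+d}$. On the lateral boundary of $\Lambda_\pm$ we have $D_t\phi_\pm=h/(2T)$ and $|\nabla\phi_\pm|\lesssim1$. Hence, for small $\delta$,
\begin{equation}\label{outflow}
(D_t\phi_\pm)\mathcal A+(\p_i\phi_\pm)\mathcal C^i\ge0
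\end{equation}
on the lateral boundary.

Suppose that the two solutions agree on $\Lambda_\pm\cap\{t\le t_1\}$, as they do for $t_1=0$. If $t_1<T$, then $r>0$ on $\Lambda_\pm\cap\{t\le t_2\}$ for some $t_2>t_1$, by continuity. On that set, the difference $z$ of the two solutions satisfies $(\mathcal AD_t+\mathcal C^i\p_i)z=O(|z|)$. We pair this equation with $z$ and integrate. The lateral flux has the favorable sign by \eqref{outflow}, so Gr\"onwall's inequality gives $z=0$ up to time $t_2$. The set of such times $t_1$ is also closed, because $r$ is continuous and $r_\pm>0$ on $\Lambda_\pm$. This proves the claim.

\medskip
\textbf{Step 3} (Contradiction). As $\delta\to0$, the map $X_\pm(T,\cdot)$ converges uniformly to $a+Tb_0(a)$. The limit is a local diffeomorphism that sends $a_\pm$ to $x_*$. By degree theory, there are points $a_\pm^\delta\to a_\pm$ with $X_\pm(T,a_\pm^\delta)=x_*$. For small $\delta$, it follows that $(T,x_*)\in\Lambda_+\cap\Lambda_-$. If a classical solution existed, Step 2 would give $b_+(T,x_*)=b_-(T,x_*)$. However, by \eqref{main2},
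\[
b_+(T,x_*)-b_-(T,x_*)\longrightarrow b_0(a_+)-b_0(a_-)=\frac{a_--a_+}T\ne0.
\]
So there is no classical solution on $[0,T]$ when $\delta$ is small. \qed

\subsection{Proof of Part 3 of Theorem \ref{thm:rough}}
The two classes are clearly disjoint. The expanding class is open, because the $C^1$ norm controls the Lipschitz constant. Now let $b_0$ be colliding, and let $\tilde b$ be $C^1$-close to it. By degree theory there is a point $\tilde a_-$ near $a_-$ with $\tilde a_-+T\tilde b(\tilde a_-)=a_++T\tilde b(a_+)$, and the determinant conditions persist. So the colliding class is open too.

It remains to approximate a field $b_0$ that is not expanding by colliding fields. For $\theta\in[0,1]$, set
\[
\Phi_\theta(a)=(1-\theta)a+\theta b_0(a),\qquad \mathfrak m(\theta)=\inf_{a\ne a'\in\Omega}\frac{|\Phi_\theta(a)-\Phi_\theta(a')|}{|a-a'|}.
\]
The function $\mathfrak m$ is continuous and $\mathfrak m(0)=1$. Since $b_0$ is not expanding, $\mathfrak m$ has a first zero $\theta_*\in(0,1]$. Given $\eta>0$, choose $\theta_1\in(\theta_*/2,\theta_*)$ with $\mathfrak m(\theta_1)<\eta$. Then choose distinct points $a_\pm\in\Omega$ such that
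\[
|\Phi_{\theta_1}(a_+)-\Phi_{\theta_1}(a_-)|<\eta h,\qquad h:=|a_+-a_-|.
\]
Fix $\chi\in C_c^\infty(\BB(0,1))$ equal to $1$ near the origin, and define
\[
\tilde b(a)=b_0(a)+\frac{\Phi_{\theta_1}(a_+)-\Phi_{\theta_1}(a_-)}{\theta_1}\,\chi\Big(\frac{a-a_-}h\Big).
\]
Then $\|\tilde b-b_0\|_{C^1}\le C\eta/\theta_*$, with $C$ depending only on $\chi$ and $\Omega$. In particular $\tilde b\in\mathcal V$ for small $\eta$.

With $T=\theta_1/(1-\theta_1)$, we have $a_++T\tilde b(a_+)=a_-+T\tilde b(a_-)$. Moreover $\nabla\tilde b(a_\pm)=\nabla b_0(a_\pm)$. Since $\mathfrak m>0$ on $[0,\theta_1]$, the matrices $\Id+t\nabla\tilde b(a_\pm)$ are invertible for $0\le t\le T$. Thus $\tilde b$ is colliding. \qed

\begin{appendices}
\section{Toolbox}\label{sec:tool}
\subsection{Proof of Lemma \ref{lem:cone}}
If $\psi(y_0)\ge1/(2L)$, then $\BB(y_0,1/(4L^2))\subset\OO$, and $\psi\ge1/(4L)$ on this ball. In this case any $e$ works, provided $c$ is small.

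Otherwise $|\nabla\psi(y_0)|\ge1/(2L)$, and we take $e=\nabla\psi(y_0)/|\nabla\psi(y_0)|$. If $c$ is small, the H\"older bound on $\nabla\psi$ gives $\xi\cdot\nabla\psi\ge1/(4L)$ on $\OO\cap\BB(y_0,2c)$, whenever $|\xi-e|<c$. So $\psi$ increases at least at this rate along each ray of the cone. The rays therefore cannot reach $\p\OO$, and \eqref{cone} follows after decreasing $c$.

Clearly $\psi\le L\dist(\cdot,\p\OO)$. Conversely, if $\psi(y_0)$ is small, then the ray from $y_0$ in the direction $-e$ reaches $\p\OO$ within distance $4L\psi(y_0)$. Hence $R\approx\dist(\cdot,\p\OO)$.

Finally, let $y,y'\in\OO$ with $h=|y-y'|\le c^2/8$, and take $y_0=y$. Then
\begin{equation}\label{twopoint}
z=y+4c^{-1}he\in\Gamma(y,c)\cap\Gamma(y',c).
\end{equation}
Integrating $\nabla f$ along the segments $[y,z]$ and $[y',z]$ gives the Lipschitz bound. For $h>c^2/8$ that bound is trivial. \qed

\subsection{Sobolev's Representation on Cones}
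For $1\le j<N$, $\ell\le c$ and $y\in\OO$, we have
\begin{equation}\label{rep}
|\nabla^jf(y)|\lesssim\ell^{-j}\sup_{\Gamma(y,\ell)}|f|+\int_{\Gamma(y,\ell)}|z-y|^{N-j-d}|\nabla^Nf(z)|\,dz.
\end{equation}
To see this for smooth $f$, choose $\varphi\in C_c^\infty(\Gamma(y,\ell))$ with $\int\varphi=1$ and $|\nabla^n\varphi|\lesssim\ell^{-d-n}$. Expand $\nabla^jf(y)$ about $z$ by Taylor's formula, to degree $N-j-1$, and integrate against $\varphi(z)$. In the polynomial terms, move all derivatives off $f$ by integration by parts; this gives the first term of \eqref{rep}. The integral remainder gives the second. By approximation, \eqref{rep} holds almost everywhere for $f\in H^N_{\rm loc}(\OO)$.

\subsection{Proof of Lemma \ref{lem:sob}}
Let $M_f$ denote the right side of \eqref{sob}. Since $N>d+2$, the function $f$ is $C^2$ in $\OO$. For $j=1,2$, we combine \eqref{rep}, \eqref{cone} and the Cauchy--Schwarz inequality to get
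\[
|\nabla^jf(y)|\lesssim M_f+M_f\Big(\int_0^c\varrho^{2(N-j)-d-1}(R(y)+\varrho)^{-\nu}\,d\varrho\Big)^{1/2}.
\]
For $j=1$ the integral is bounded, because $2(N-1)>d+\nu$. For $j=2$ we use
\[
(R+\varrho)^{-\nu}\le R^{2s-4}\varrho^{4-2s-\nu},\qquad 2(N-s)>d+\nu,
\]
and obtain $|\nabla^2f|\lesssim M_fR^{s-2}$.

Now integrate $\nabla^2f$ along the two segments given by \eqref{twopoint}. On each segment, \eqref{cone} bounds $R$ from below by a multiple of the distance to the vertex. Therefore
\[
|\nabla f(y)-\nabla f(y')|\lesssim M_f\int_0^{Ch}\varrho^{s-2}\,d\varrho\lesssim M_fh^{s-1}.
\]
This proves \eqref{sob}.

For \eqref{interp}, Taylor's formula along the rays of $\Gamma(y,\ell)$ gives
\[
|\nabla f(y)|\lesssim\ell^{-1}\|f\|_{L^\infty}+\ell^{s'-1}\|f\|_{C^{s'}}.
\]
Taking $\ell=c(\|f\|_{L^\infty}/\|f\|_{C^{s'}})^{1/s'}$ yields $\|f\|_{C^1}\lesssim\|f\|_{L^\infty}^{1-1/s'}\|f\|_{C^{s'}}^{1/s'}$. It remains to note that the $(s-1)$-H\"older seminorm of $\nabla f$ is at most $(2\|f\|_{C^1})^{1-\theta}\|f\|_{C^{s'}}^\theta$, where $\theta=(s-1)/(s'-1)$. \qed

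\subsection{Proof of Lemma \ref{lem:prod}}
Extend the function
\[
F=R^{(\sigma-1)/2}|\nabla^NS|+R^{\sigma/2}|\nabla^NW|
\]
by zero outside $\OO$, and let $F^*$ be its Hardy--Littlewood maximal function. Then $\|F^*\|_{L^2}\lesssim\sqrt E$ and $F\le F^*$ almost everywhere. Also, for each fixed $\theta>0$,
\begin{equation}\label{max}
\int_{|z-y|<\ell}|z-y|^{\theta-d}F(z)\,dz\lesssim\ell^\theta F^*(y).
\end{equation}
All pointwise bounds below hold for almost every $y\in\OO$.

\medskip
\textbf{Part (i).} Put $\omega=R(y)^{\sigma/2}$. For $Z\in\{S,W\}$, apply \eqref{rep} to $Z-Z(y)$. By \eqref{cone} and \eqref{max},
\[
|\nabla^jZ(y)|\lesssim A\ell^{1-j}+\ell^{N-j}F^*(y)/\omega,\qquad1\le j\le N,\quad\ell\le c.
\]
(For $j=N$ this is just $F\le F^*$.) Choose $\ell$ by
\[
\ell^{1-N}=c^{1-N}+\frac{F^*(y)}{A\omega}.
\]
Then $|\nabla^jZ(y)|\lesssim A\ell^{1-j}$ for all $1\le j\le N$. By \eqref{range} we have $\sum_i(n_i-1)\le N-1$. Since $\ell\le1$, it follows that
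\[
\omega\,\Pi(y)\lesssim\omega A^k\ell^{1-N}\lesssim A^{k-1}\big(A+F^*(y)\big).
\]
Taking $L^2$ norms proves (i).

\medskip
\textbf{Part (ii).} Put $\omega=R(y)^{(\sigma-1)/2}$. By \eqref{cone}, for $z\in\Gamma(y,c)$,
\[
\omega\lesssim R(z)^{(\sigma-1)/2}\qquad\text{and}\qquad\omega\lesssim|z-y|^{-1/2}R(z)^{\sigma/2}.
\]
Apply \eqref{rep} to $W-W(y)$, and to $S$ minus its first-order Taylor polynomial at $y$. This gives
\begin{align*}
|\nabla^jW(y)|&\lesssim A\ell^{1-j}+\ell^{N-j-1/2}F^*(y)/\omega,&&1\le j\le N-1,\\
|\nabla^jS(y)|&\lesssim A\ell^{3/2-j}+\ell^{N-j}F^*(y)/\omega,&&2\le j\le N.
\end{align*}
This time choose $\ell$ by
\[
\ell^{3/2-N}=c^{3/2-N}+\frac{F^*(y)}{A\omega}.
\]
Then in each line the first term dominates the second. We also have $|\nabla S|\le A$.

By \eqref{range} and the hypothesis of (ii), $\Pi$ has no factor $\nabla^NW$. There are two cases.
\begin{itemize}
\item If $\Pi$ has a factor $\nabla^jS$ with $j\ge2$, then $\Pi\lesssim A^k\ell^{1/2-\sum(n_i-1)}\le A^k\ell^{3/2-N}$.
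\item Otherwise $\Pi$ has a factor $\nabla S$, and all its factors have order at most $N-1$. Then $\sum(n_i-1)\le N-2$. This is clear for $k\le2$, and it follows from \eqref{range} for $k\ge3$. Hence $\Pi\lesssim A^k\ell^{2-N}\le A^k\ell^{3/2-N}$.
\end{itemize}
In both cases $\omega\,\Pi(y)\lesssim A^{k-1}(A+F^*(y))$, and (ii) follows. \qed
\end{appendices}

\end{document}
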